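\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\BB{\mathbf{B}}
\def\Z{\mathbb{Z}}
\def\Sg{\mathcal{S}}
\def\Gb{\overline{G}}
\def\Kr{\mathsf{K}}
\def\Lk{\operatorname{Lk}}
\def\Mov{\operatorname{Mov}}
\def\diam{\operatorname{diam}}
\def\cleq{\preccurlyeq}

\title{Every complex braid group is a Garside group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the braid group of every finite complex reflection group is a Garside group; this was open for~$G_{31}$. In the irreducible case of rank at least two, the braid group and each of its finite index subgroups admit infinitely many pairwise non-isomorphic Garside monoids. For type~$(e,e,r)$ this answers a question of Corran and Picantin. Both results come from a general one: a weak Garside group with acylindrically hyperbolic central quotient is a Garside group.
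\end{abstract}
\maketitle

\section{Introduction}

To a finite complex reflection group~$W$, Brou\'e, Malle and Rouquier~\cite{bmr} attach a braid group~$\BB(W)$, the fundamental group of the space of regular orbits. For real~$W$, most of what is known about~$\BB(W)$ rests on the divisibility theory of a submonoid~\cite{brsa,del}, which Dehornoy and Paris~\cite{dp} axiomatised under the name of Garside monoid. It is natural to ask whether every~$\BB(W)$ contains such a monoid, and how many there can be.

\subsection{The known Garside structures}

An irreducible group~$W$ either belongs to the series~$G(de,e,r)$ or is one of~$G_4,\ldots,G_{37}$. For~$\BB(e,e,r)$, one Garside structure is due to Bessis and Corran~\cite{bc} and a second to Corran and Picantin~\cite{cp}, who ask whether there are others. Birman and Brendle~\cite{bb} ask the same for the ordinary braid groups. Neaime~\cite{neaime} has since realised the monoid of~\cite{cp} as one of a finite family of interval monoids.

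Bessis~\cite{bessis} constructed a dual Garside monoid for every well-generated group, and rank two is covered by~\cite{dp,picantin}. For~$\BB(de,e,r)$ with~$d\ge2$, Corran, Lee and Lee~\cite{cll} found a structure with infinitely many simples. This group is a twisted form of the product of~$\Z$ with an affine Artin group of type~$A$, and Haettel and Huang~\cite{hh} proved that this product is Garside; we claim no novelty for mere existence in this family.

The group~$G_{31}$ is recorded as the remaining open case in~\cite{gobet}. Its braid group is a \emph{weak} Garside group, that is, a vertex group of a Garside groupoid~\cite{bessis,garnier}. The groupoid has 88~objects, whereas a Garside monoid has only one.

\subsection{The results}

Throughout, a Garside monoid has finitely many simples.

\begin{theorem}\label{th:main}
The braid group of every finite complex reflection group~$W$ is a Garside group. If~$W$ is irreducible of rank at least two, then every finite index subgroup of~$\BB(W)$ is the group of fractions of infinitely many pairwise non-isomorphic Garside monoids.
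\end{theorem}

The second statement applies to~$\BB(e,e,r)$ and to the $r$-strand braid group for~$r\ge3$, and so answers the two questions above. It also shows that pure braid groups are Garside groups. We deduce it from the following theorem, whose terms are made precise in Subsection~\ref{ss:background}.

\begin{theorem}\label{th:general}
Let~$G$ be a weak Garside group whose central quotient is acylindrically hyperbolic. Then~$G$ is the group of fractions of infinitely many pairwise non-isomorphic Garside monoids, each having a generator of the centre of~$G$ as a Garside element.
\end{theorem}

\subsection{The method and its sources}

A weak Garside group acts freely on a lattice with finitely many orbits, and we need a lattice with a single orbit. We first increase the number of orbits, by coning off a long contracting geodesic and completing. Around the cone point there is then enough room to merge all the orbits by attaching triangles, without changing the group.

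Several ingredients are adapted from earlier work. The use of girth conditions to obtain lattices follows Haettel and Huang~\cite{hh}. Calvez and Wiest showed that normal forms containing both atoms and coatoms give contracting elements in spherical Artin groups~\cite{cw1}, and that Morse elements of Garside groups are strongly contracting~\cite{cw2}; we prove the versions we need for lattices with several orbits. Our control of the completion is modelled on the stable intervals of Lang~\cite{lang} and the coarse Helly property of~\cite{helly}. The subdivided lattices are those of Bessis~\cite{bessiscat}.

\bigbreak

Section~\ref{s:lattices} produces the geodesic (Proposition~\ref{p:geodesic}). In Section~\ref{s:hub} we cone it off (Proposition~\ref{p:hub}). In Section~\ref{s:one} we merge the orbits and prove Theorem~\ref{th:general}. Section~\ref{s:braid} checks the hypothesis of that theorem for complex braid groups, and proves Theorem~\ref{th:main}.

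\section{Lattices and their geodesics}\label{s:lattices}

In this section we translate Garside theory into the language of lattices and study the geodesics of the associated graph.

\subsection{Background on Garside theory}\label{ss:background}

A \emph{Garside monoid} is a cancellative monoid without non-trivial units, with lcm's and gcd's on both sides, and with a \emph{Garside element}: an element whose left and right divisors form the same finite generating set. A \emph{Garside group} is the group of fractions of such a monoid.

A \emph{$G$-lattice}~$(L,\Delta)$ is a non-empty lattice~$L$ on which the group~$G$ acts freely by automorphisms with finitely many orbits, together with an automorphism~$\Delta$ commuting with~$G$, such that:
\begin{itemize}
\item for all~$x$, we have $x<\Delta x$ and the interval~$[x,\Delta x]$ is finite;
\item for all~$x,y$, we have $x\le\Delta^ky$ for some~$k$;
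\item some~$z\in G$, necessarily central, acts as a positive power of~$\Delta$.
\end{itemize}
The group~$G$ is \emph{weak Garside} if it admits a $G$-lattice, and $G/\langle z\rangle$ is then its \emph{central quotient}. A Garside group with Garside element~$\delta$ is an example, with~$L=G$ and~$\Delta x=x\delta$. A $G$-lattice is also an $H$-lattice for every~$H$ of finite index in~$G$.

For~$x\le y$, the elements~$y_i=y\wedge\Delta^ix$ satisfy $y_i\le y_{i+1}\le\Delta y_i$. Hence all intervals are finite, and $y\le\Delta x$ whenever $y$ covers~$x$. The group~$G$ is torsion-free, because a finite subgroup fixes the join of an orbit.

A \emph{simple} is the $G$-orbit of a pair~$(x,y)$ with~$x\le y\le\Delta x$. It is \emph{proper} if~$x<y<\Delta x$, an \emph{atom} if $y$ covers~$x$, and a \emph{coatom} if $\Delta x$ covers~$y$. Its \emph{factors} are the simples~$(x',y')$ with~$x\le x'\le y'\le y$. The \emph{link}~$\Lk(x)$ is the comparability graph of the open interval between~$x$ and~$\Delta x$; its vertices are the proper simples starting at~$x$. When~$\Delta=z$, the \emph{complement} of~$s=(x,y)$ is~$\bar s=(y,zx)$. It satisfies~$\bar{\bar s}=s$, and we call~$s$ and~$\bar s$ the \emph{ends} of~$s$.

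\begin{lemma}\label{l:normal}
Under the hypothesis of Theorem~\ref{th:general}, we may assume that $\Delta=z$ generates the centre of~$G$, that $\Gb=G/\langle z\rangle$ is acylindrically hyperbolic with no non-trivial finite normal subgroup, and that~$L$ has an automorphism~$\eta$ commuting with~$G$ such that~$x<\eta x$ for all~$x$ and~$\eta^5=z$.
\end{lemma}

\begin{proof}
The central quotient has a maximal finite normal subgroup~\cite[Theorem~2.24]{dgo}, and the quotient by it is acylindrically hyperbolic~\cite[Lemma~3.9]{mo}. The preimage of this subgroup in~$G$ is torsion-free and virtually cyclic, hence generated by some~$z_0$ with~$z_0^k=z$, $k>0$. As~$z$ is central, so is~$z_0$. It generates the centre, since acylindrically hyperbolic groups have finite centre.

The sublattice~$L_0=\{x\mid x\le z_0x\}$ contains $\bigwedge_{0\le i<k}z_0^iy$ for every~$y$, and $(L_0,z_0)$ is a $G$-lattice. Now replace~$L_0$ by the lattice of non-decreasing sequences~$(x_i)_{i\in\Z}$ in~$L_0$ with~$x_{i+5}=z_0x_i$, and let~$\eta$ be the shift.
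\end{proof}

\subsection{Distances}

For any $G$-lattice, put
\begin{gather*}
d(x,y)=\min\{k\in\Z\mid x\le\Delta^ky\},\qquad \rho(x,y)=d(x,y)+d(y,x),\\
\tau(x,v,y)=d(x,v)+d(v,y)-d(x,y).
\end{gather*}
The function~$d$ satisfies the triangle inequality, and
\begin{equation}\label{e:max}
\begin{split}
d(x,y\wedge y')&=\max(d(x,y),d(x,y')),\\
d(x\vee x',y)&=\max(d(x,y),d(x',y)).
\end{split}
\end{equation}
Both~$\rho$ and~$\tau$ descend to~$Y=L/\langle\Delta\rangle$, on which $\rho$ is a metric. The function~$\tau$ is non-negative and 1-Lipschitz in each variable. It vanishes when~$v$ lies on a geodesic from~$x$ to~$y$. We use the same letter for an element of~$L$ and its image in~$Y$.

\begin{lemma}\label{l:graph}
The metric~$\rho$ is that of a connected locally finite graph on~$Y$, on which $G/\langle z\rangle$ acts properly and cocompactly. The points~$x\wedge y$ and~$x\vee y$ each lie on a geodesic from~$x$ to~$y$. Any two points of a ball are joined by a geodesic inside that ball.
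\end{lemma}

\begin{proof}
For~$x\le y$, the points~$y\wedge\Delta^ix$ with~$-d(x,y)\le i\le d(y,x)$ form a path of length~$\rho(x,y)$ inside~$[x,y]$. For incomparable~$x,y$ and~$m=x\wedge y$, formula~\eqref{e:max} gives $\rho(x,m)+\rho(m,y)\le d(x,y)+d(y,x)$. The case of the join is dual. Finally, the ball of radius~$k$ about~$v$ is the image of the finite sublattice~$[v,\Delta^kv]$.
\end{proof}

\subsection{Gated geodesics}

Call a geodesic~$\gamma$ of~$Y$ \emph{$K$-gated} if there is a map~$\pi:Y\to\gamma$ such that
\begin{equation}\label{e:gate}
\tau(x,\pi x,c)\le K\quad\text{and}\quad\tau(c,\pi x,x)\le K\qquad\text{for all }x\in Y,\ c\in\gamma.
\end{equation}
Adding these inequalities gives
\begin{equation}\label{e:closest}
\rho(x,c)\ge\rho(x,\pi x)+\rho(\pi x,c)-2K .
\end{equation}
Thus~$\pi$ is coarsely a closest point projection. Part~(b) below is the inequality of Behrstock~\cite{behrstock}.

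\begin{lemma}\label{l:gate}
Let~$\gamma,\gamma'$ be $K$-gated, with maps~$\pi,\pi'$.
\begin{itemize}
\item[(a)] If~$\rho(\pi x,\pi y)>4K$, then
\[d(x,y)\ge d(x,\pi x)+d(\pi x,\pi y)+d(\pi y,y)-4K,\]
and hence $\rho(x,y)\ge\rho(x,\pi x)+\rho(\pi x,\pi y)+\rho(\pi y,y)-8K$.
\item[(b)] For every~$x$, we have $\rho(\pi x,\pi\pi'x)\le8K$ or $\rho(\pi'x,\pi'\pi x)\le8K$.
\item[(c)] If~$x,y\in\gamma'$ and~$\rho(\pi x,\pi y)>4K$, then $\pi x$ is within~$6K$ of~$\gamma'$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Put~$a=\pi x$ and~$b=\pi y$, and choose lifts with~$d(x,y)=d(x,a)=0$. The element~$x'=a\wedge y$ satisfies~$x\le x'\le a$, so $\tau(x',a,c)\le\tau(x,a,c)\le K$ for all~$c\in\gamma$. Hence
\[\rho(a,\pi x')=\tau(x',a,\pi x')+\tau(x',\pi x',a)\le2K,\]
and so~$\tau(b,a,x')\le3K$. With~\eqref{e:max} and~$x'\le y$, this gives
\[\max(d(b,a),d(b,y))\ge d(b,a)+d(a,y)-3K.\]
Moreover $d(a,y)\ge d(a,b)+d(b,y)-K$ by~\eqref{e:gate}. If the maximum were~$d(b,y)$, we would get~$\rho(a,b)\le4K$. So~$d(a,y)\le3K$, whence $d(a,b)+d(b,y)\le4K$, as required.

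(b) If the first inequality fails, (a) gives~$\rho(x,\pi'x)>\rho(x,\pi x)$. If the second fails, it gives the opposite.

(c) For~$v=\pi x$, the sum~$\rho(x,v)+\rho(v,y)$ is at most~$\rho(x,y)+8K$ by~(a). It is at least~$\rho(x,y)+2\rho(v,\pi'v)-4K$ by~\eqref{e:closest}.
\end{proof}

Recall that a set is \emph{Morse} if quasi-geodesics with endpoints on it stay near it, with bounds depending only on their constants.

\begin{lemma}\label{l:morse}
A finite Morse geodesic~$\gamma$ is $K$-gated, with~$K$ depending only on its Morse bounds.
\end{lemma}

\begin{proof}
Let~$x\in L$. Lift the endpoints~$a,b$ of~$\gamma$ so that~$d(x,a)=d(x,b)=0$. Then~$m=a\wedge b$ satisfies~$\tau(x,m,a)=\tau(x,m,b)=0$. By Lemma~\ref{l:graph}, $m$ is within a Morse bound~$\mu$ of some~$\alpha\in\gamma$. For~$c\in\gamma$ between~$\alpha$ and~$b$ we have $\tau(x,\alpha,c)\le\tau(x,\alpha,b)\le\mu$, and likewise between~$\alpha$ and~$a$. Dually, there is~$\beta\in\gamma$ with~$\tau(c,\beta,x)\le\mu$ for all~$c\in\gamma$. It suffices to bound~$k=\rho(\alpha,\beta)$.

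Put~$R=d(x,\alpha)+d(\alpha,\beta)+d(\beta,x)$. Then~$\rho(x,\alpha)$ and~$\rho(x,\beta)$ are at most~$R$, while $\rho(x,c)\ge R-2\mu$ for all~$c\in\gamma$. Suppose~$k$ large and put~$t=\lfloor k/4\rfloor\le R/2$. Travel a distance~$t$ towards~$x$ from each of~$\alpha$ and~$\beta$. Join the two points so obtained by a geodesic inside the ball of radius~$R-t$ about~$x$. This produces a path from~$\alpha$ to~$\beta$ in three pieces, of total length at most~$2k$.

The two outer pieces are at least~$k/2$ apart. Take points on an outer piece and on the middle piece, at distances~$s$ and~$u$ from their junction. They are at least~$u-s$ apart, and also at least~$s-2\mu$ apart, as one sees by comparing their distances to~$x$. So they are at least~$(s+u-4\mu)/3$ apart. The path is therefore a quasi-geodesic with constants depending only on~$\mu$. Its middle piece is at distance at least~$t-2\mu$ from~$\gamma$, so~$t$ is bounded.
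\end{proof}

\subsection{A geodesic with small overlaps}

\begin{proposition}\label{p:geodesic}
In the situation of Lemma~\ref{l:normal} there is a constant~$K$ with the following property. For every~$\lambda$ there are~$B\ge1$ and a $K$-gated geodesic~$\gamma$ of length at least~$\lambda B$ such that $\diam\pi(g\gamma)\le B$ for all~$g\in\Gb\setminus\{1\}$.
\end{proposition}

\begin{proof}
By~\cite[Theorem~2.24]{dgo}, $\Gb$ contains a hyperbolically embedded free group~$F=\langle a,b\rangle$ of rank two. This subgroup is Morse, hence undistorted~\cite{sisto}. For~$g\notin F$ the group~$F\cap gFg^{-1}$ is finite~\cite[Proposition~4.33]{dgo}, hence trivial.

Fix~$y\in Y$. Let~$\gamma$ be a geodesic from~$y$ to~$wy$, where~$w=ab\,ab^2\cdots ab^k$. Independently of~$k$, it is Morse and at bounded Hausdorff distance from the image of the path~$[1,w]$ in the Cayley tree of~$F$. So~$\gamma$ is $K$-gated for a fixed~$K$, and its length grows like~$k^2$. By Lemma~\ref{l:gate}(c), it suffices to show that two points of~$\gamma$ within~$6K$ of~$g\gamma$ are at distance~$O(k)$, uniformly in~$g\ne1$.

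By the Morse property, two such points yield a subpath~$I$ of~$[1,w]$, of length comparable to their distance, which stays uniformly close to~$g[1,w]$. Suppose~$g\in F$. Then, up to a bounded error, $I$ is contained in~$g[1,w]$, and so spells a word occurring at two different places in~$w$. Such a word contains no~$ab^ia$, and has length at most~$2k+1$.

Suppose~$g\notin F$. For each~$f\in I$ there is~$f'\in F$ such that~$f^{-1}gf'$ lies in a fixed finite set. Distinct~$f$ give distinct elements, because~$F\cap gFg^{-1}$ is trivial. Hence~$I$ has bounded length.
\end{proof}

\section{A lattice with a hub}\label{s:hub}

We keep the situation of Lemma~\ref{l:normal}. This section constructs a new lattice in which one link is very large.

\begin{proposition}\label{p:hub}
For all~$n,D\ge1$ there are a $G$-lattice~$(L',z)$, a point~$o\in L'$ and proper simples~$a_i=(o,g_io)$, $1\le i\le n$, such that:
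\begin{itemize}
\item[(i)] the $2n$ ends of the~$a_i$ are pairwise at distance at least~$D$ in~$\Lk(o)$;
\item[(ii)] if~$\bar s$ is a factor of some~$a_i$, then~$s$ is neither an atom nor a factor of any~$a_j$.
\end{itemize}
\end{proposition}

We define an ordered set~$P$ containing~$L$, compare its distances with those of~$L$, and take for~$L'$ the completion of~$P$.

\subsection{The construction}

Put~$E=6D+1$ and~$J=2nE$. Take~$\gamma=(c_0,\ldots,c_N)$ and~$B$ from Proposition~\ref{p:geodesic}, and put~$S=\lfloor N/J\rfloor$. The constants implied by~$O(B)$ are independent of~$\lambda$, and $a\approx b$ means~$a-b=O(B)$. We take~$\lambda$ so large that each of the finitely many terms~$O(B)$ below is less than~$S/100$. By contrast, the letters~$C$ and~$C_k$ denote constants that may depend on~$\lambda$ and may change from line to line.

Lift the~$c_i$ to~$L$ so that~$d(c_0,c_i)-d(c_i,c_0)\in\{0,1\}$. Since~$\gamma$ is a geodesic, we get
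\[d(c_i,c_j)\approx\tfrac12|i-j|.\]
Choose~$p_0,\ldots,p_J$ in a single $G$-orbit with~$d(p_j,c_{jS})\approx d(c_{jS},p_j)\approx0$, and put
\[(\ell_j,u_j)=\begin{cases}(p_j,\eta p_j)&\text{for $j$ odd,}\\(\eta p_j,\eta^2p_j)&\text{for $j$ even.}\end{cases}\]
Let~$P$ be the disjoint union of~$L$ and of a free orbit~$Go$, whose points we call \emph{hubs}. Let~$\le'$ be the preorder generated by the order of~$L$ and the relations
\[g\ell_j\le'go\le'gu_j\qquad(g\in G,\ 0\le j\le J).\]
Define~$d',\rho',\tau'$ from~$\le'$ and~$z$ as before.

A \emph{cone} is a $\langle z\rangle$-orbit of hubs. The \emph{attaching points} of the cone~$\sigma$ of~$go$ are the translates of the~$g\ell_j$ and~$gu_j$ by~$\langle z\rangle$. For~$x\in L$, let~$t_\sigma(x)$ be the index~$i$ such that~$\pi(g^{-1}x)=c_i$. For the cone of~$o$ we write~$t(x)$; thus~$t(\ell_j)\approx t(u_j)\approx jS$.

By Lemma~\ref{l:gate}(a), $|t_\sigma(x)-t_\sigma(y)|\le\rho(x,y)+8K$. By Proposition~\ref{p:geodesic}, $t_\sigma$ varies by~$O(B)$ on the attaching points of any other cone. With Lemma~\ref{l:gate}(b), this gives~$B_0=O(B)$ such that
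\begin{equation}\label{e:behrstock}
|t_\sigma(x)-t_\sigma(v')|\le B_0\quad\text{or}\quad|t_{\sigma'}(x)-t_{\sigma'}(v)|\le B_0
\end{equation}
for all~$x\in L$ and all attaching points~$v,v'$ of distinct cones~$\sigma,\sigma'$.

\subsection{Routes}

A \emph{route} from~$x\in L$ to~$y\in L$ is a sequence
\[x=b_0,\ (a_1,b_1),\ \ldots,\ (a_m,b_m),\ a_{m+1}=y,\]
in which each \emph{passage}~$(a_i,b_i)$ has the form~$(g\ell_j,gu_{j'})$. Such a passage \emph{uses} the cone~$\sigma_i$ of~$go$. The \emph{legs} of the route are the pairs~$(b_i,a_{i+1})$, and its \emph{cost} is~$\sum_id(b_i,a_{i+1})$. Translating a passage by~$z$ does not change the cost. Hence~$d'(x,y)$ is the infimum of the costs of routes from~$x$ to~$y$. (Until Subsection~\ref{ss:hubproof}, the letters~$a_i$ refer to routes.)

A route is \emph{reduced} if consecutive passages use distinct cones and deleting any one passage increases the cost. We have~$d(u_{j'},\ell_j)\ge1$ for all~$j,j'$, so merging two consecutive passages through one cone lowers the cost. Thus any route can be reduced without increasing its cost or using new cones.

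\begin{lemma}\label{l:reduced}
In a reduced route from~$x$ to~$y$, write~$t_i=t_{\sigma_i}$. Then, for~$1\le i\le m$,
\[t_i(x)\approx t_i(b_{i-1}),\qquad t_i(y)\approx t_i(a_{i+1}),\qquad|t_i(x)-t_i(y)|\ge S/3.\]
\end{lemma}

\begin{proof}
After a translation, $(a_i,b_i)=(\ell_j,u_{j'})$. Here~$j\ne j'$, for otherwise~$a_i\le b_i$ and the passage could be deleted. Put~$p=t(b_{i-1})$ and~$q=t(a_{i+1})$. By~\eqref{e:gate}, the two legs adjacent to the passage together cost at least
\begin{equation}\label{e:passage}
d(b_{i-1},c_p)+\tfrac12|p-jS|+\tfrac12|j'S-q|+d(c_q,a_{i+1})-O(B).
\end{equation}
The leg obtained by deleting the passage costs more than this, but at most $d(b_{i-1},c_p)+\frac12|p-q|+d(c_q,a_{i+1})+O(B)$. Hence
\[|p-q|\ge|p-jS|+|j'S-q|-O(B)\ge S-|p-q|-O(B),\]
that is, $|t_i(b_{i-1})-t_i(a_{i+1})|\ge S/2-O(B)$.

We now show by induction that~$|t_i(x)-t_i(b_{i-1})|\le B_0$. This is trivial for~$i=1$. If it holds for some~$i<m$, then~$|t_i(x)-t_i(a_{i+1})|>B_0$, and~\eqref{e:behrstock} gives it for~$i+1$. The argument for~$y$ is symmetric.
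\end{proof}

In particular, $d'(x,y)=d(x,y)$ when~$\rho(x,y)\le S/4$. So~$d'(x,x)=0$, the function~$d'$ is finite, and~$\rho',\tau'\ge0$. We call a reduced route of minimal cost \emph{optimal}.

\begin{lemma}\label{l:cross}
Put~$p=t(x)$ and~$q=t(y)$, and suppose~$|p-q|\ge S/8$. A reduced route from~$x$ to~$y$ not using the cone of~$o$ costs at least
\[d'(x,c_p)+\tfrac12|p-q|+d'(c_q,y)-O(B).\]
If~$|p-q|\ge2S$, then~$\tau'(x,o,y)=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:reduced}, for each~$i$ one of~$t_i(x),t_i(y)$ differs from~$t_i(\ell_0)$ by more than~$B_0$. By~\eqref{e:behrstock}, $t(a_i)$ and~$t(b_i)$ are then both~$\approx p$ or both~$\approx q$. So some leg has~$t(b_i)\approx p$ and~$t(a_{i+1})\approx q$. Applying Lemma~\ref{l:gate}(a) to this leg gives the bound.

Passing through~$o$ shows that~$d'(c_p,c_q)\le S/2+O(B)$. So for~$|p-q|\ge2S$ an optimal route must use the cone of~$o$.
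\end{proof}

\begin{lemma}\label{l:proper}
Let~$x,y\in L$.
\begin{itemize}
\item[(a)] We have~$\rho'(o,x)\ge1$.
\item[(b)] If~$\rho'(x,y)\le1$, then~$d'(x,y)=d(x,y)$.
\item[(c)] If~$\rho'(x,y)\le k$, then~$\rho(x,y)\le C_k$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) It suffices to show that every route from a point~$u_{j'}$ to a point~$\ell_j$ costs at least~$1$. If it uses the cone of~$o$, it splits into two routes of the same kind with fewer passages, and we use induction. Otherwise we may suppose it reduced. For~$j=j'$ it has no passage, and costs~$d(u_j,\ell_j)\ge1$. For~$j\ne j'$, Lemma~\ref{l:cross} shows that it costs at least~$S/2-O(B)$.

(b), (c) Put~$k=\rho'(x,y)$. Take optimal routes~$R$ from~$x$ to~$y$ and~$R'$ from~$y$ to~$x$. If neither has a passage, there is nothing to prove. Otherwise, say~$R$ uses the cone of~$o$. We show that~$k\ge2$, and that there are~$x',y'\in L$ with
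\[\rho'(x,x')<k,\qquad\rho'(y,y')<k,\qquad\rho(x',y')\le C.\]
This proves~(b), and~(c) follows by induction.

If~$R'$ also uses this cone, then~$k=\rho'(x,o)+\rho'(o,y)$, and both terms are positive by~(a). Take for~$x'$ and~$y'$ the points where~$R$ and~$R'$ enter the cone. They satisfy $\rho'(x,x')\le\rho'(x,o)$ and $\rho'(y,y')\le\rho'(y,o)$.

If not, take~$x'=c_{t(x)}$ and~$y'=c_{t(y)}$. By Lemma~\ref{l:reduced} and~\eqref{e:passage}, $R$ costs at least~$d'(x,x')+d'(y',y)-O(B)$. By Lemma~\ref{l:cross}, $R'$ costs at least~$d'(y,y')+S/6+d'(x',x)-O(B)$. Hence~$k\ge\rho'(x,x')+\rho'(y',y)+2$.
\end{proof}

It follows that~$\le'$ is a partial order, that $\rho'$-balls in~$P/\langle z\rangle$ are finite, and that intervals in~$P$ are finite. Also~$x\le'zx$ for all~$x\in P$, and~$y\le'zx$ whenever~$y$ covers~$x$.

\subsection{Comparing the two distances}

For~$x,y\in L$, let~$s(x,y)=d(x,y)-d'(x,y)$ be the \emph{saving}. We have $s\ge0$ and
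\[s(x,y)+s(y,x)=\rho(x,y)-\rho'(x,y)\le\rho(x,y).\]

Say that a cone~$\sigma$ \emph{separates}~$x$ from~$y$ if~$|t_\sigma(x)-t_\sigma(y)|\ge S/8$. In that case every attaching point~$a$ of~$\sigma$ satisfies
\begin{equation}\label{e:separate}
\tau(x,a,y)\le C\qquad\text{and}\qquad\tau'(x,a,y)\le C.
\end{equation}
The first bound comes from Lemma~\ref{l:gate}(a). The second holds because an optimal route either uses~$\sigma$ or falls under Lemma~\ref{l:cross}. By Lemma~\ref{l:reduced}, if a reduced route from~$x$ to~$y$ uses~$\sigma$, then for every~$v\in L$ the cone~$\sigma$ separates~$v$ from~$x$ or from~$y$.

\begin{lemma}\label{l:compare}
Let~$v\in L$.
\begin{itemize}
\item[(a)] For~$x,y\in L$, we have~$s(x,y)\le s(x,v)+s(v,y)+C$.
\item[(b)] For~$x,y\in P$ with~$\tau'(x,v,y)\le k$, there is~$b\in P$ with~$\tau'(x,b,y)=0$ and~$\rho'(b,v)\le C_k$.
\end{itemize}
\end{lemma}

\begin{proof}
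(a) Take an optimal route from~$x$ to~$y$, and put~$a_0=x$. Let~$i\le m$ be the largest index with~$\tau(x,a_i,v)\le C$, where~$C$ is the constant of~\eqref{e:separate}. Then~$\tau(v,a_{i+1},y)\le C$. By the triangle inequality, $\tau(a_i,v,a_{i+1})\le\tau(x,v,y)+2C$. Since~$\rho(a_i,b_i)$ is bounded, we obtain
\begin{equation}\label{e:leg}
\tau'(x,v,y)\le\tau(b_i,v,a_{i+1})\le\tau(x,v,y)+C.
\end{equation}
Here the first inequality comes from diverting the leg~$(b_i,a_{i+1})$ through~$v$. The inequality between the outer terms is~(a).

(b) If~$y\in\langle z\rangle x$, take~$b=x$. Otherwise, if~$x$ or~$y$ is a hub, replace it by the adjacent point of a chain realising~$d'(x,y)$. This increases~$k$ by at most~$2$, so we may assume~$x,y\in L$.

We first bound~$\tau(x,v,y)$. Take an optimal route from~$x$ to~$v$, with~$a_0=x$. Each of its points~$a_i$ satisfies~$\tau'(a_i,v,y)\le k$. Let~$i\le m$ be the largest index with~$\tau(x,a_i,y)\le C$, and put~$x_1=a_i$. Either~$a_{i+1}=v$, or its cone separates~$v$ from~$y$. In both cases
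\[\rho'(a_{i+1},v)=\tau'(a_{i+1},v,y)+\tau'(v,a_{i+1},y)\le k+C,\]
and so~$\rho(a_{i+1},v)\le C_k$. From~$x_1$ to~$v$ the route consists of at most one passage, one leg, and a route from~$a_{i+1}$ to~$v$. Therefore~$s(x_1,v)\le C_k$. We also have
\[\tau'(x_1,v,y)\le k,\qquad\tau(x,v,y)\le\tau(x_1,v,y)+C.\]
The symmetric argument, applied to~$(x_1,v,y)$, gives~$y_1$ with
\[s(v,y_1)\le C_k,\qquad\tau'(x_1,v,y_1)\le k,\qquad\tau(x_1,v,y)\le\tau(x_1,v,y_1)+C.\]
As $\tau(x_1,v,y_1)\le\tau'(x_1,v,y_1)+s(x_1,v)+s(v,y_1)$, we conclude that~$\tau(x,v,y)\le C_k$.

By~\eqref{e:leg}, an optimal route from~$x$ to~$y$ has a leg~$(b',a')$ with~$\tau(b',v,a')\le C_k$. Translate~$b'$ and~$v$ by powers of~$z$ so that~$d(b',a')=d(v,a')=0$; then~$d(b',v)\le C_k$. The element~$b=b'\vee v$ satisfies~$b'\le b\le a'$ and~$v\le b\le z^{C_k}v$, as required.
\end{proof}

\subsection{The completion}

A \emph{cut} of~$P$ is a pair~$h=(X,U)$ of non-empty subsets, where~$X$ is the set of all lower bounds of~$U$ and~$U$ is the set of all upper bounds of~$X$. Let~$L'$ be the set of cuts, ordered by inclusion of~$X$. This is the Dedekind--MacNeille completion of~$P$ without its top and bottom. As~$P$ is directed in both senses, $L'$ is a lattice containing~$P$. We keep the symbol~$\le'$ for its order.

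\begin{lemma}\label{l:completion}
The pair~$(L',z)$ is a $G$-lattice.
\end{lemma}

\begin{proof}
\emph{Step 1: every cut~$h=(X,U)$ lies between~$v$ and~$z^Cv$ for some~$v\in L$.} For~$v\in L$ put
\[f(v)=\max_{x\in X\cap L}d'(x,v),\qquad f^*(v)=\max_{y\in U\cap L}d'(v,y),\]
and~$w(v)=f(v)+f^*(v)$. Every hub lies between some~$\ell\in L$ and~$z\ell$. Hence $z^{-f^*(v)-1}v\le'h\le'z^{f(v)+1}v$, and in particular~$w\ge-2$. Choose~$v$ minimising~$w$. We must bound~$w(v)$, and may suppose it positive.

For~$x\in X\cap L$ and~$y\in U\cap L$, put~$\hat x=z^{-s(x,v)}x$ and~$\hat y=z^{s(v,y)}y$. In~$L$ we have~$\hat x\le z^{f(v)}v$ and~$z^{-f^*(v)}v\le\hat y$. By Lemma~\ref{l:compare}(a),
\[d(\hat x,\hat y)\le d'(x,y)+C\le C.\]
Let~$v'$ be the join in~$L$ of~$z^{-f^*(v)}v$ and all the~$\hat x$; it exists because intervals are finite. Then~$\rho(v,v')\le w(v)$, and~$\hat x\le v'\le z^C\hat y$. Using Lemma~\ref{l:compare}(a) again,
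\begin{align*}
d'(x,v')&\le s(x,v)-s(x,v')\le s(v',v)+C,\\
d'(v',y)&\le C+s(v,y)-s(v',y)\le s(v,v')+2C.
\end{align*}
Therefore
\[w(v)\le w(v')\le\rho(v,v')-\rho'(v,v')+3C.\]
Since~$\rho(v,v')\le w(v)$, this forces~$\rho'(v,v')\le3C$. By Lemma~\ref{l:proper}(c), $\rho(v,v')$ is bounded, and hence so is~$w(v)$.

\emph{Step 2: for~$v\in L$, only finitely many cuts lie between~$v$ and~$z^kv$.} We claim that there is a finite set~$A\subset P$ with the following property: whenever~$x\le'z^kv$, $v\le'y$ and~$x\le'y$ in~$P$, some~$b\in A$ satisfies~$x\le'b\le'y$.

To see this, choose~$q\in P$ maximal subject to~$x\le'q$, $q\le'y$ and~$q\le'z^kv$. If~$q=z^kv$, take~$b=q$. Otherwise some element covering~$q$ is not below~$y$, so~$d'(q,y)=0$ and~$\tau'(q,v,y)\le k$. Lemma~\ref{l:compare}(b) provides~$b$ with~$\rho'(b,v)\le C_k$, which we translate so that~$d'(q,b)=d'(b,y)=0$. Then~$d'(b,v)\ge0$ and~$d'(v,b)\ge-k$, which confines~$b$ to a finite set. This proves the claim.

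Now let~$(X,U)$ lie between~$v$ and~$z^kv$, and put~$A_y=\{b\in A\mid b\le'y\}$. By the claim, $X$ consists of those~$x\le'z^kv$ which, for every~$y\in U$, lie below an element of~$A_y$. So~$X$ is determined by the family~$\{A_y\mid y\in U\}$ of subsets of~$A$.

\emph{Step 3.} By Steps~1 and~2, there are finitely many $G$-orbits of cuts, and intervals are finite. The stabiliser of~$h$ permutes the finite non-empty set of~$v\in L$ with~$v\le'h\le'z^Cv$. So it is finite, hence trivial. Finally~$h\le'zh$, because~$X$ is downward closed.
\end{proof}

\subsection{Proof of Proposition~\ref{p:hub}}\label{ss:hubproof}

For~$1\le i\le n$, put~$j=(2i-1)E$ and~$j'=2iE$; these are odd and even respectively. Define~$g_i$ by~$g_ip_{j'}=p_j$. Then
\begin{equation}\label{e:loop}
p_j<'o<'\eta p_j<'g_io<'\eta^2p_j<'zp_j<'zo.
\end{equation}
So~$a_i=(o,g_io)$ is a proper simple. Its ends are the vertices~$g_io$ and~$zg_i^{-1}o$ of~$\Lk(o)$.

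(i) Extend~$t$ to the hubs outside the cone of~$o$, by evaluating it at one of their attaching points. The choice changes the value by~$O(B)$. We have~$t(g_io)\approx jS$ and~$t(zg_i^{-1}o)\approx j'S$.

Let~$o<'h<'zo$. There are~$x,y\in P$ with~$x\le'h\le'y$, $x\not\le'o$ and~$zo\not\le'y$; call them a lower and an upper \emph{witness} for~$h$. Neither belongs to the cone of~$o$, and~$\tau'(x,o,y)\ge1$. Hence
\[|t(x)-t(y)|\le2S+O(B).\]
This is clear if~$x$ and~$y$ are hubs of one cone. Otherwise it follows from Lemma~\ref{l:cross}, after replacing hubs by the adjacent points of a chain realising~$d'(x,y)$.

Put~$\theta(h)=t(x)$ for some lower witness~$x$, choosing~$x=h$ when~$h\in P$. If~$h\le'h'$, then a lower witness for~$h$ is also one for~$h'$. Comparing with an upper witness for~$h'$ gives~$|\theta(h)-\theta(h')|\le5S$. The values of~$\theta$ on the~$2n$ ends differ pairwise by at least~$ES-O(B)\ge5DS$. This proves~(i).

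(ii) Let~$s=(x,y)$, and suppose that~$\bar s$ is a factor of some~$a_i$. By~\eqref{e:loop}, there is~$p'\in L$ with~$p'\le'y\le'zx\le'\eta^2p'$. Then~$x\le'\eta^{-3}p'<'\eta^{-1}p'<'y$, so~$s$ is not an atom.

If~$s$ were a factor of some~$a_j$, we would also have~$p\le'x\le'y\le'\eta^2p$ with~$p\in L$. This gives
\[p'\le'\eta^2p\le'zp\le'\eta^2p'\le'zp'.\]
By Lemma~\ref{l:proper}(b), these inequalities hold in~$L$. But then~$\eta^5p\le\eta^2p'\le\eta^4p$, which is absurd.\qed

\section{From several orbits to one}\label{s:one}

In this section we work only with finite data. We explain how triangles can be attached to a set of simples, and then choose triangles that merge all the orbits of~$L'$.

\subsection{Germs}

By a \emph{germ} we mean a finite set~$\Sg$ with an involution~$s\mapsto\bar s$, an element~$1$ with~$\Delta:=\bar1\ne1$, and a set of triples called \emph{triangles}. The set of triangles must be stable under cyclic permutation and satisfy:
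\begin{itemize}
\item[(T1)] two entries~$r,s$ of a triangle~$(r,s,t)$ determine the third;
\item[(T2)] $(1,s,t)$ is a triangle if and only if~$t=\bar s$;
\item[(T3)] if~$(r,s,\bar q)$ and~$(q,t,w)$ are triangles, then so are~$(s,t,\bar q')$ and~$(r,q',w)$ for some~$q'$;
\item[(T4)] the relation~$\cleq$ is a lattice order, where~$r\cleq q$ means that some~$(r,s,\bar q)$ is a triangle.
\end{itemize}
Write~$rs=q$ when~$(r,s,\bar q)$ is a triangle. By (T1)--(T3) and cyclic symmetry, this partial product has unit~$1$, and it is cancellative and associative on both sides. In particular~$\cleq$ is transitive even without~(T4).

An element is \emph{proper} if it differs from~$1$ and~$\Delta$. The comparability graph of the proper elements is~$\Lk(\Sg)$. We call~$s$ a \emph{factor} of~$a$ if~$rs\cleq a$ for some~$r$. Let~$M(\Sg)$ and~$\Gamma(\Sg)$ be the monoid and the group generated by~$\Sg$ subject to the relations~$rs=q$. The element~$\Delta$ is central in both, since~$s\Delta=s\bar ss=\Delta s$.

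\begin{proposition}\label{p:germ}
The monoid~$M(\Sg)$ is a Garside monoid with Garside element~$\Delta$. The divisors of~$\Delta$ form a copy of~$\Sg$, and the group of fractions is~$\Gamma(\Sg)$.
\end{proposition}

\begin{proof}
We use~\cite[Corollary~5.25]{ddm}: a partial product that is associative, left-cancellative, right-Noetherian and admits right lcm's generates a left-cancellative monoid, in which it embeds as a Garside family. In particular every element of~$M(\Sg)$ has a greatest left divisor in~$\Sg$. The same result applies to the opposite product, because~$s\mapsto\bar s$ carries right divisibility to the reverse of~$\cleq$. So~$M(\Sg)$ is cancellative.

By associativity, $\Sg$ is closed under taking divisors. Hence it is the set of left divisors, and of right divisors, of~$\Delta$, and there are no non-trivial units. Joins in~$\Sg$ are right lcm's in~$M(\Sg)$. Iterating them gives a right lcm for any two elements, and shows that each element has finitely many left divisors. Left gcd's therefore exist. The other side is symmetric.
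\end{proof}

\subsection{Attaching triangles}

To \emph{insert} a finite lattice~$I$, with at least two elements, from~$x$ to~$y$ in an ordered set is to identify the bottom of~$I$ with~$x$ and its top with~$y$, and to take the order generated.

\begin{lemma}\label{l:insert}
Let~$x,y$ be elements of a finite lattice, other than its bottom and top. Suppose that~$x<y$, or that~$x$ and~$y$ are at distance at least~$6$ in the comparability graph of the lattice deprived of its bottom and top. Then inserting~$I$ from~$x$ to~$y$ gives a lattice.
\end{lemma}

\begin{proof}
The result is an ordered set with a least element, so it suffices to find joins. Two new elements have their join in~$I$. The join of a new element~$v$ and an old element~$q$ is~$v$ if~$q\le x$, and is~$y\vee q$ otherwise.

Two old elements~$p,q$ keep their join if~$x<y$, or if both or neither of them lie below~$x$. In the remaining case, say~$p\le x$ and~$q\not\le x$, with~$p$ not the bottom. Their upper bounds are then the elements above~$p\vee q$ or above~$y\vee q$. One of these two joins is the top, since otherwise $x,\ p,\ p\vee q,\ q,\ y\vee q,\ y$ would be a path of length at most~$5$. The other is the required join.
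\end{proof}

Let~$\mathcal F$ be a finite family of triples~$(a,b,c)$ of proper elements of a germ~$\Sg$. We call~$a,b,c$ the \emph{sides} of the triple, and the pairs~$\{\bar a,b\}$, $\{\bar b,c\}$, $\{\bar c,a\}$ its \emph{corners}.

\begin{proposition}\label{p:attach}
Assume that:
\begin{itemize}
\item[(H1)] there is no~$s$ such that both~$s$ and~$\bar s$ are factors of sides;
\item[(H2)] when all the corners are added to~$\Lk(\Sg)$ as new edges, no cycle of length at most~$16$ contains a corner.
\end{itemize}
Then~$\Sg$ is contained in a germ~$\Sg'$ such that~$\Gamma(\Sg')$ is the quotient of~$\Gamma(\Sg)$ by the relations~$abc=\Delta$, for~$(a,b,c)\in\mathcal F$.
\end{proposition}

\begin{proof}
For each triple, let~$Q$ be the lattice obtained by stacking the intervals
\[\ldots,[1,a],[1,b],[1,c],[1,a],\ldots\]
so that the top of each is the bottom of the next. We call these intervals \emph{blocks}, and their common points \emph{junctions}. Let~$T$ be the shift by three blocks.

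An \emph{arrow} is a pair~$(x,y)$ with~$x\le y\le Tx$, taken modulo~$T$. Its complement is~$(y,Tx)$. An arrow is \emph{direct} if~$x$ and~$y$ lie in one block. It is then labelled by the factor~$x^{-1}y$ of the corresponding side, and its complement is labelled by the complement of that factor. Every other arrow is \emph{new} and serves as its own label.

Let~$\Sg'$ consist of~$\Sg$ and the new arrows. Its triangles are those of~$\Sg$, together with the triples of labels of the chains~$x\le y\le w\le Tx$ in the lattices~$Q$. If one arrow of such a chain is the complement of a direct arrow, then, up to cyclic permutation, the three points lie in one block, and the triangle belongs to~$\Sg$. So in an \emph{added} triangle, that is, one not belonging to~$\Sg$, every arrow is direct or new. Axiom~(T2) is clear.

\emph{Axiom (T1).} We may assume~$r,s\ne1$. If~$r$ or~$s$ is new, it determines~$Q$ and two points of the chain, and the other label determines the third point. Suppose instead that~$r,s\in\Sg$ and that~$(r,s,t)$ is added. Then~$r$ and~$s$ are direct and meet at a junction, say between sides~$a$ and~$b$. Thus~$\bar a\cleq\bar r$ and~$s\cleq b$.

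If~$rs$ were defined in~$\Sg$, we would have~$s\cleq\bar r$. The path~$b,s,\bar r,\bar a$ would then contradict~(H2). If~$r$ and~$s$ also met at a second junction, the two corners would lie on a closed path of length at most~$6$, again contradicting~(H2).

\emph{Axiom (T3).} If~$q$ is new, the triangles~$(r,s,\bar q)$ and~$(q,t,w)$ fit together into a chain~$x\le x_1\le x_2\le x_3\le Tx$ in one~$Q$. We take for~$q'$ the label of~$(x_1,x_3)$.

If~$q\in\Sg$, then by~(H1) at most one of the two triangles is added. If neither is, we use~(T3) in~$\Sg$. If one is, its arrow labelled~$q$ or~$\bar q$ is direct. The other triangle factorises this label in~$\Sg$, and so determines a point of the block lying between the endpoints of the arrow. We again obtain a chain of four points in~$Q$.

\emph{Axiom (T4).} For each point~$x$ of~$Q/T$, the new arrows starting at~$x$ correspond to the interior of an interval of~$Q$. If~$x$ is interior to~$[1,a]$, this interval is the stack of~$[1,b]$ and~$[1,c]$. Its ends are labelled~$x^{-1}a$ and~$\bar x$, and these are proper with~$x^{-1}a\prec\bar x$. If~$x$ is the junction between~$a$ and~$b$, the interval is~$[1,c]$, and its ends are labelled~$b$ and~$\bar a$. Since~$\cleq$ is transitive, $(\Sg',\cleq)$ is obtained from~$(\Sg,\cleq)$ by inserting these intervals.

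Perform the insertions at the junctions first, one at a time. By~(H1) we never have~$\bar a\cleq b'$ for sides~$a,b'$, so no comparability passes through two of these insertions. Send each element inserted from~$b$ to~$\bar a$ to~$b$. Then comparable proper elements are sent to vertices at distance at most~$3$ in the graph formed by~$\Lk(\Sg)$ and the corners already treated. By~(H2), the two elements of the next corner are at distance at least~$16$ in that graph. So they are at distance at least~$6$ in the current lattice, and Lemma~\ref{l:insert} applies. The remaining insertions are between comparable elements, so the lemma applies to them too.

\emph{The group.} Each new arrow is a product of two direct ones, and~$(a,b,c)$ is a triangle of~$\Sg'$. Conversely, work in the quotient of~$\Gamma(\Sg)$ by the relations~$abc=\Delta$. Multiplying direct labels defines a map~$\phi$ from~$Q$ to this group with~$\phi(Tx)=\Delta\phi(x)$. The assignment~$(x,y)\mapsto\phi(x)^{-1}\phi(y)$ agrees with the labels in~$\Sg$ and respects all triangles. These two constructions give mutually inverse homomorphisms.
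\end{proof}

\subsection{Proof of Theorem~\ref{th:general}}

Apply Proposition~\ref{p:hub} with~$n=7\cdot8^{16}$ and~$D=32$. Call the $G$-orbits in~$L'$ \emph{objects}, and write~$o$ also for the object of~$o$. Every object can be reached from~$o$ along atoms. So we may choose a spanning tree made of atoms~$e_u$, one for each object~$u\ne o$, where~$e_u$ goes from the parent of~$u$ to~$u$.

Fix a large integer~$m$. Let~$\Sg$ consist of~$1$, $\Delta$, the proper simples of~$L'$, and~$2m$ further elements~$t_1,\bar t_1,\ldots,t_m,\bar t_m$. Its triangles are those required by~(T2) and those given by the chains~$x\le'y\le'w\le'zx$ of~$L'$, where~$(x,x)$ is read as~$1$ and~$(x,zx)$ as~$\Delta$. This is a germ. Its link is the disjoint union of the links of the objects and of the isolated vertices~$t_j,\bar t_j$.

\subsubsection{The group of~$\Sg$}

Consider the 2-complex with vertex set~$L'$, with an edge for each pair~$x<'y\le'zx$, and with a face for each chain~$x<'y<'w\le'zx$. Any two increasing edge paths from~$x$ to~$y$ are homotopic. This follows by induction on the size of~$[x,y]$: if the paths start with~$x_1$ and~$x_2$, both can be rerouted through~$x_1\vee x_2\le'zx$. As~$L'$ is directed, the complex is simply connected, and its quotient by~$G$ has fundamental group~$G$.

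Identifying the vertices of this quotient adds the free generators~$e_u$. Identifying the loops~$(x,zx)$ with one another makes these generators commute with~$z$. Hence
\begin{equation}\label{e:group}
\Gamma(\Sg)=\langle\,G,\ e_u,\ t_j\mid z\text{ commutes with all }e_u\text{ and }t_j\,\rangle,
\end{equation}
where~$\Delta=z$ and~$a_i=g_i$.

We now build a family~$\mathcal F$ by adding corners to~$\Lk(\Sg)$ one at a time. Each corner will join two vertices at distance at least~$16$ in the current graph, which ensures~(H2).

\subsubsection{Making room}

Call \emph{letters} the~$a_i$ and those~$t_j$ that have already been treated. At step~$j$, for~$1\le j\le m$, we add a triple~$(a,b,t_j)$, where~$a$ and~$b$ are distinct letters. We also maintain an auxiliary graph on the letters, initially without edges, in which step~$j$ joins~$a$, $b$ and~$t_j$ pairwise.

Ends of distinct letters are then always at distance at least~$\min(32,k)$, where~$k$ is the distance between these letters in the auxiliary graph. Indeed, a path passing from one letter to another either follows a corner, or runs in~$\Lk(o)$ between ends of distinct~$a_i$.

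The auxiliary graph has average degree less than~$6$, so more than~$n/7=8^{16}$ letters have degree at most~$6$. We always choose~$a$ and~$b$ among these, so that all degrees stay at most~$8$. A ball of radius~$15$ then has fewer than~$8^{16}$ vertices, and we can take~$a$ and~$b$ at distance at least~$16$. This makes the corner~$\{\bar a,b\}$ admissible. Each of the other two corners involves an isolated vertex.

After~$m$ steps the degrees are still at most~$8$. So we can select at least~$m/8^{32}$ letters such that ends of distinct selected letters are at distance at least~$32$. We take~$m$ so large that there are at least twice as many selected letters as objects.

\subsubsection{Merging the objects}

Treat the objects~$u\ne o$ in turn, parents first. At most one selected letter has an end within distance~$15$ of~$e_u$. Choose two other selected letters~$a,a'$, add the triple~$(a,a',e_u)$, and remove~$a$ and~$a'$ from the selection.

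The corner~$\{\bar a,a'\}$ is admissible. So is~$\{\bar a',e_u\}$, since all four ends of~$a$ and~$a'$ are at distance at least~$16$ from~$e_u$. Finally, $\bar e_u$ lies in~$\Lk(u)$, which no corner has yet touched. So~$\{\bar e_u,a\}$ joins two different components.

The remaining selected letters stay at distance at least~$32$ from one another. Indeed, consider a path between two of them that uses one of the three new corners. Its parts before the first and after the last such corner lie in the previous graph. Either one of these parts reaches an end of~$a$ or~$a'$, or both reach~$e_u$. In each case their total length is at least~$32$.

\subsubsection{End of the proof}

The sides of~$\mathcal F$ are among the~$a_i$, the~$t_j$ and the~$e_u$. The element~$\bar t_j$ is not a factor of any side. The element~$\bar e_u$ goes from~$u$ to its parent, so it is none of the~$e_{u'}$. Together with Proposition~\ref{p:hub}(ii), this gives~(H1).

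By Propositions~\ref{p:attach} and~\ref{p:germ}, $M(\Sg')$ is a Garside monoid. Its group is the quotient of~\eqref{e:group} by the relations~$abt_j=z$ and~$aa'e_u=z$. Taken in order, these relations express each~$t_j$ and each~$e_u$ exactly once as an element of~$G$, and the commutation relations then become trivial. So the group is~$G$, and the Garside element is~$z$.

No added triangle contains~$\bar t_j$, because~$\bar t_j$ is neither new nor a factor of a side. So~$t_1,\ldots,t_m$ are distinct atoms of~$M(\Sg')$. A Garside monoid has finitely many atoms, and~$m$ is arbitrarily large. We therefore obtain infinitely many isomorphism types.\qed

\section{Complex braid groups}\label{s:braid}

It remains to prove that the central quotients of complex braid groups are acylindrically hyperbolic. We reduce this to a property of finite lattices, verify that property for non-crossing partitions, and then treat~$G_{31}$.

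\subsection{A criterion}

Two elements of a finite lattice are \emph{complementary} if their meet is the bottom and their join is the top. Let~$\sim$ be the equivalence relation generated by being complementary to a common element. Call a lattice of height at least two \emph{linked} if some atom is equivalent to some coatom. A \emph{Kreweras map} is an anti-automorphism~$\Kr$ such that~$y$ and~$\Kr y$ are complementary for every~$y$.

\begin{proposition}\label{p:criterion}
Let~$(L,\Delta)$ be a $G$-lattice. Suppose that every interval~$[x,\Delta x]$ has a Kreweras map, and that one of these intervals is linked. Then the central quotient of every finite index subgroup of~$G$ is virtually cyclic or acylindrically hyperbolic.
\end{proposition}

\begin{proof}
\emph{Step 1: a periodic line.} Choose the Kreweras maps $G$-equivariantly. The map~$\partial(x,y)=(y,\Delta x)$ permutes the proper simples. Form a directed graph on the proper simples, with~$s\to t$ when~$\partial s$ and~$t$ start at the same object and are complementary there. The maps~$\kappa^\pm=\Kr^{\pm1}\partial$ are permutations of a finite set, and~$s\to\kappa^\pm s$. So~$s$ and~$\kappa^\pm s$ lie in the same strongly connected component.

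Suppose~$s\to t$, and define~$s'$ by~$\partial s'=\Kr t$. Then~$\kappa^-s'=t$. Also~$s'\to\kappa^+s$, because~$\Kr t$ and~$\Kr\partial s$ are complementary. Hence there is a directed path from~$t$ back to~$s$. It follows that simples complementary to a common element lie in the same strongly connected component. By hypothesis, some closed walk therefore contains both an atom and a coatom.

Let~$k$ be the length of this walk. Unrolling it gives a sequence~$(v_i)_{i\in\Z}$ in~$L$ and an element~$g\in G$ with~$gv_i=v_{i+k}$, $v_i<v_{i+1}<\Delta v_i$, and
\[\Delta v_{i-1}\wedge v_{i+1}=v_i,\qquad\Delta v_{i-1}\vee v_{i+1}=\Delta v_i.\]

\emph{Step 2: the line is gated.} Fix~$x\in L$, and put~$f(i)=d(x,v_i)$ and~$h(i)=d(v_i,x)$. At each step, $f$ drops by~$0$ or~$1$ and~$h$ grows by~$0$ or~$1$. By~\eqref{e:max},
\[f(i)=\max(f(i-1)-1,f(i+1)),\qquad h(i)+1=\max(h(i-1)+1,h(i+1)).\]
So a drop of~$f$ is preceded by a drop, and a rise of~$h$ is followed by a rise. Taking~$x=v_j$ gives~$d(v_j,v_i)=\max(0,j-i)$; thus the line is a geodesic of~$Y$. For general~$x$, the functions~$f$ and~$h$ are within bounded distance of those for~$v_0$. Hence there are integers~$\alpha,\beta$ with
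\[f(i)=f(\alpha)+\max(0,\alpha-i),\qquad h(i)=h(\beta)+\max(0,i-\beta).\]
In other words, $\tau(x,v_\alpha,v_i)=\tau(v_i,v_\beta,x)=0$ for all~$i$. We show that~$|\alpha-\beta|<k$.

Suppose~$\alpha\le i<\beta$. Translate~$x$ by a power of~$\Delta$ so that~$f(i)=f(i+1)=0$. Then~$q=h(i)=h(i+1)$ is positive. If~$(v_i,v_{i+1})$ were a coatom, we would have~$\Delta v_i=v_{i+1}\vee\Delta x\le\Delta^qx$. This contradicts~$h(i)=q$.

Suppose~$\beta\le i<\alpha$. Translate~$x$ so that~$f(i)=1$ and~$f(i+1)=0$. Then~$q=h(i)$ is non-negative, for otherwise~$x=\Delta v_i\le v_{i+1}$. If~$(v_i,v_{i+1})$ were an atom, we would have~$v_{i+1}=v_i\vee x\le\Delta^qx$. This contradicts~$h(i+1)=q+1$.

Any~$k$ consecutive steps include an atom and a coatom. So~$|\alpha-\beta|<k$, and the line is $k$-gated.

\emph{Step 3.} By~\eqref{e:closest} and Lemma~\ref{l:gate}(a), balls disjoint from the line have uniformly bounded closest point projections to it. That is, $g$ and its non-trivial powers are strongly contracting. A group acting properly on a geodesic space with a strongly contracting loxodromic element is virtually cyclic or acylindrically hyperbolic, by~\cite[Theorem~H]{bbf} and~\cite[Theorem~1.2]{osin}.
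\end{proof}

\subsection{Non-crossing partitions}\label{ss:nc}

Let~$W$ be an irreducible well-generated group of rank~$n\ge2$, generated by reflections of order two. Let~$c$ be a Coxeter element, and let~$[1,c]$ be the interval below~$c$ for the order defined by reflection length. We use the following facts from~\cite[Sections~7 and~8]{bessis}.
\begin{itemize}
\item The interval~$[1,c]$ is a lattice, graded by the dimension of~$\Mov(w)=\operatorname{im}(w-1)$. It is the lattice of simples of the dual Garside monoid of~$\BB(W)$, whose Garside element we denote by~$\delta$.
\item The Hurwitz action is transitive on the reduced decompositions of~$c$ into reflections, and each of these decompositions generates~$W$.
\end{itemize}
For a reduced product in~$[1,c]$, the space~$\Mov$ is the direct sum of those of the factors, and the product is the join of the factors. For~$w\le c$, the map~$y\mapsto y^{-1}w$ is a Kreweras map of~$[1,w]$.

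\begin{lemma}\label{l:nc}
The lattice~$[1,c]$ is linked.
\end{lemma}

\begin{proof}
\emph{Step 1: let~$c=awb$ be reduced, with~$a_1\le a$ and~$b_1\le b$. If~$x,x'$ are complementary to some~$y$ in~$[1,w]$, then~$a_1xb_1\sim a_1x'b_1$.} Hurwitz moves, which conjugate~$w$, $x$, $x'$ and~$y$ simultaneously, reduce this to the case~$a_1=a$ and~$b_1=1$. We show that~$ax$ and~$yb$ are complementary; the same then holds for~$ax'$ and~$yb$. Their join lies above~$a$, $b$ and~$x\vee y=w$, so it is~$c$. Comparing the spaces~$\Mov$ gives~$aw\wedge wb=w$, $ax\wedge w=x$ and~$yb\wedge w=y$. Hence their meet is~$x\wedge y=1$.

\emph{Step 2: elements of the same rank are equivalent.} For a reduced decomposition~$f=(r_1,\ldots,r_n)$ of~$c$ and~$I\subset\{1,\ldots,n\}$, let~$f_I$ be the ordered product of the~$r_i$ with~$i\in I$. If~$r_i$ and~$r_{i+1}$ do not commute, then~$[1,r_ir_{i+1}]$ has at least three atoms. Any two of these are complementary to a third. By Step~1, the class of~$f_I$ is thus unchanged if we exchange~$i$ and~$i+1$ in~$I$.

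For the same reason, the class of~$f_I$ is unchanged if we perform a Hurwitz move at~$(i,i+1)$ and also exchange~$i$ and~$i+1$ in~$I$. (When the two reflections commute, $f_I$ itself is unchanged.) Any two entries~$r_i,r_j$ can be made adjacent by Hurwitz moves that do not alter them. So we may exchange~$i$ and~$j$ in~$I$ whenever~$r_i$ and~$r_j$ do not commute. Since~$W$ is irreducible, the non-commutation graph of~$f$ is connected. Hence the class of~$f_I$ depends only on~$|I|$, and by Hurwitz transitivity it does not depend on~$f$.

\emph{Step 3: changing the rank.} For~$n=2$ there is nothing to prove, so let~$n\ge3$. Choose~$I$ with three elements spanning a connected subgraph, and put~$w=f_I$. We claim that two atoms~$r,r'$ of~$[1,w]$ have join~$w$.

Suppose not. Then any two atoms of~$[1,w]$ have a join of rank two, and dually any two coatoms meet in an atom. So the atoms give a finite subset of the projective plane of~$\Mov(w)$ that is closed under intersecting the lines it spans. By the choice of~$I$, two of these lines each contain at least three points of the subset. Hence it contains four points in general position. In characteristic zero, four such points generate an infinite configuration. This contradiction proves the claim.

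Both~$r$ and the rank two element~$r'^{-1}w$ are complementary to~$r'$ in~$[1,w]$. For~$1\le k\le n-2$, write~$c=awb$ with~$a$ of rank~$k-1$. By Step~1, the elements~$ar$ and~$ar'^{-1}w$, of ranks~$k$ and~$k+1$, are equivalent. Together with Step~2, this links the atoms to the coatoms.
\end{proof}

\subsection{The group~$G_{31}$}

We use~\cite[Theorem~12.4]{bessis}. Let~$W$ be irreducible and well-generated with Coxeter number~$h$, and let~$k$ be a regular number for~$W$. That theorem states that the $k$-th roots of~$\delta^h$ in~$\BB(W)$ exist and form one conjugacy class. It also states that the centraliser of such a root is isomorphic to the braid group of the centraliser in~$W$ of a regular element of order~$k$.

For~$W$ of type~$E_8$, we have~$h=30$, and~$\delta^{15}$ is central. The numbers~$4$, $10$ and~$20$ are regular, and the centraliser for~$k=4$ is~$G_{31}$. The lattice below is a form of the groupoid of~\cite{bessis,garnier}.

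\begin{lemma}\label{l:g31}
The group~$\BB(G_{31})$ has a lattice satisfying the hypotheses of Proposition~\ref{p:criterion}.
\end{lemma}

\begin{proof}
Let~$\varepsilon$ be a $20$-th root of~$\delta^{30}$ in~$\BB(E_8)$. Its square is conjugate to~$\delta^3$, so we may assume~$\varepsilon^2=\delta^3$. The element~$\xi=\varepsilon^5$ satisfies~$\xi^2=\delta^{15}$, so its centraliser~$G$ is isomorphic to~$\BB(G_{31})$.

Order~$\BB(E_8)$ by left divisibility for the dual monoid. The map~$\Delta x=\xi x\delta^{-7}$ is a lattice automorphism commuting with left multiplication by~$G$. It satisfies~$\Delta^2x=x\delta$ and~$\Delta^{15}x=\xi x$. The sublattice~$L=\{x\mid x\le\Delta x\}$ contains~$x_0=1\wedge\Delta1$.

For~$x\in L$, the element~$u_x=x^{-1}\Delta x$ divides~$\delta$, and has length~$60-56=4$. It determines~$x^{-1}\xi x$, hence the orbit~$Gx$. So~$(L,\Delta)$ is a $G$-lattice. If~$x\le y\le\Delta x$, then~$y\le\Delta y$. Thus the interval~$[x,\Delta x]$ of~$L$ is isomorphic to~$[1,u_x]$, and has a Kreweras map.

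The automorphism~$x\mapsto\varepsilon^2x\delta^{-3}$ fixes~$1$ and commutes with~$\Delta$, so it fixes~$x_0$. Hence~$\delta^3=x_0^{-1}\varepsilon^2x_0$ commutes with~$x_0^{-1}\xi x_0=u_{x_0}\delta^7$, and therefore with~$u_{x_0}$. The image~$u$ of~$u_{x_0}$ in~$W$ is a Coxeter element of the parabolic subgroup whose roots are those in~$\Mov(u)$~\cite{bessisdual}. This simply-laced root system of rank four is stable under~$c^6$.

No exponent of~$E_8$ is divisible by~$5$, so~$c^6$ fixes no non-zero vector. It therefore acts on this root system with order~$5$. Among the types~$A_4$, $D_4$, $A_3A_1$, $A_2^2$, $A_2A_1^2$ and~$A_1^4$, only~$A_4$ has an automorphism of order~$5$. By Lemma~\ref{l:nc}, the interval~$[1,u_{x_0}]$ is linked.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Let~$W$ be irreducible of rank at least two, and let~$H$ have finite index in~$\BB(W)$. For~$d\ge2$, the group~$\BB(de,e,r)$ has finite index in the Artin group of type~$B_r$~\cite{bmr,cll}. So we may assume that~$W$ is well-generated or exceptional.

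In rank two, $\BB(W)$ is then known to be a Garside group~\cite{dp,picantin,bessis}, so~$H$ is weak Garside. The pure braid group is the product of~$\Z$ and a non-abelian free group. Hence the central quotient of~$H$ is virtually free and not virtually cyclic, and so it is acylindrically hyperbolic.

In rank at least three, $W$ is well-generated or equal to~$G_{31}$. In the first case we may assume that its reflections have order two, without changing~$\BB(W)$~\cite[Section~2]{bessis}. Proposition~\ref{p:criterion} then applies, by Lemma~\ref{l:nc} for the dual structure or by Lemma~\ref{l:g31}. The abelianisation of the pure braid group has rank equal to the number of reflecting hyperplanes, which is at least three. So the central quotient of~$H$ is not virtually cyclic, and is again acylindrically hyperbolic.

In all cases Theorem~\ref{th:general} applies to~$H$, which proves the second statement. The braid group of an arbitrary~$W$ is the direct product of the braid groups of its irreducible factors, and these are infinite cyclic in rank one. A direct product of Garside groups is a Garside group, so the first statement follows.\qed

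\subsection{Conclusion}

The monoids obtained here are very large, and their atoms have no apparent relation with the reflections of~$W$. They settle the existence of Garside structures, but they are no substitute for the structures of~\cite{bc,cp,bessis} in computations. The following question is left open.

\begin{question}
Does~$\BB(G_{31})$ admit a Garside structure whose atoms are braid reflections?
\end{question}

\begin{thebibliography}{99}

\bibitem{behrstock} J.~Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006).

\bibitem{bessisdual} D.~Bessis, \emph{The dual braid monoid}, Ann. Sci. \'Ecole Norm. Sup. \textbf{36} (2003).

\bibitem{bessiscat} D.~Bessis, \emph{Garside categories, periodic loops and cyclic sets}, arXiv:math/0610778.

\bibitem{bessis} D.~Bessis, \emph{Finite complex reflection arrangements are $K(\pi,1)$}, Ann. of Math. \textbf{181} (2015).

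\bibitem{bc} D.~Bessis and R.~Corran, \emph{Non-crossing partitions of type $(e,e,r)$}, Adv. Math. \textbf{202} (2006).

\bibitem{bbf} M.~Bestvina, K.~Bromberg and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES \textbf{122} (2015).

\bibitem{bb} J.~Birman and T.~Brendle, \emph{Braids: a survey}, in Handbook of knot theory, Elsevier, 2005.

\bibitem{brsa} E.~Brieskorn and K.~Saito, \emph{Artin-Gruppen und Coxeter-Gruppen}, Invent. Math. \textbf{17} (1972).

\bibitem{bmr} M.~Brou\'e, G.~Malle and R.~Rouquier, \emph{Complex reflection groups, braid groups, Hecke algebras}, J. Reine Angew. Math. \textbf{500} (1998).

\bibitem{cw1} M.~Calvez and B.~Wiest, \emph{Acylindrical hyperbolicity and Artin--Tits groups of spherical type}, arXiv:1606.07778.

\bibitem{cw2} M.~Calvez and B.~Wiest, \emph{Morse elements in Garside groups are strongly contracting}, arXiv:2106.14826.

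\bibitem{helly} J.~Chalopin, V.~Chepoi, A.~Genevois, H.~Hirai and D.~Osajda, \emph{Helly groups}, Geom. Topol. \textbf{29} (2025).

\bibitem{cll} R.~Corran, E.-K.~Lee and S.-J.~Lee, \emph{Braid groups of imprimitive complex reflection groups}, J. Algebra \textbf{427} (2015).

\bibitem{cp} R.~Corran and M.~Picantin, \emph{A new Garside structure for braid groups of type $(e,e,r)$}, arXiv:0901.0645.

\bibitem{dgo} F.~Dahmani, V.~Guirardel and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017).

\bibitem{ddm} P.~Dehornoy, F.~Digne and J.~Michel, \emph{Garside families and Garside germs}, J. Algebra \textbf{380} (2013); numbering as in arXiv:1208.3362.

\bibitem{dp} P.~Dehornoy and L.~Paris, \emph{Gaussian groups and Garside groups, two generalisations of Artin groups}, Proc. London Math. Soc. \textbf{79} (1999).

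\bibitem{del} P.~Deligne, \emph{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. \textbf{17} (1972).

\bibitem{garnier} O.~Garnier, \emph{Springer categories for regular centralizers in well-generated complex braid groups}, arXiv:2306.13022.

\bibitem{gobet} T.~Gobet, \emph{On torus knot groups and a submonoid of the braid group}, arXiv:2007.10772.

\bibitem{hh} T.~Haettel and J.~Huang, \emph{New Garside structures and applications to Artin groups}, arXiv:2305.11622.

\bibitem{lang} U.~Lang, \emph{Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. \textbf{5} (2013).

\bibitem{mo} A.~Minasyan and D.~Osin, \emph{Acylindrical hyperbolicity of groups acting on trees}, Math. Ann. \textbf{362} (2015).

\bibitem{neaime} G.~Neaime, \emph{Interval Garside structures for the complex braid groups $B(e,e,n)$}, Trans. Amer. Math. Soc. \textbf{372} (2019).

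\bibitem{osin} D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem{picantin} M.~Picantin, \emph{Petits groupes gaussiens}, Ph.D. thesis, Universit\'e de Caen, 2000.

\bibitem{sisto} A.~Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. \textbf{283} (2016).

\end{thebibliography}

\end{document}
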